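\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\GW}{\operatorname{GW}}

\newtheorem{df}{Definition}
\newtheorem{thm}[df]{Theorem}
\newtheorem{lem}[df]{Lemma}
\newtheorem{prop}[df]{Proposition}

\begin{document}

\title[Exotic symplectic Calabi--Yau structures]{Coisotropic Luttinger surgery and infinitely many symplectic Calabi--Yau structures on a projective threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
We show that coisotropic Luttinger surgery can change the Gromov--Witten invariants of a symplectic 6-manifold with $c_1=0$ while preserving its diffeomorphism type. It follows that the Calabi--Yau hypersurface of bidegree $(2,4)$ in $\CP^1\times\CP^3$ carries infinitely many cohomologous symplectic forms with $c_1=0$, no two of which are deformation equivalent. All but finitely many of them are not deformation equivalent to any K\"ahler form.
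\end{abstract}

\section{Introduction}

In this article we apply the coisotropic Luttinger surgery of Baldridge and Kirk \cite{BK} to the uniqueness problem for symplectic Calabi--Yau structures, that is, for symplectic forms with $c_1=0$. We show that a single closed 6-manifold can carry infinitely many of them, and that this happens on a familiar projective threefold.

\begin{thm}\label{main}
Let $V\subset\CP^1\times\CP^3$ be a smooth hypersurface of bidegree $(2,4)$. Coisotropic surgery on a 4-torus produces symplectic forms $\omega_n$, $n\in\ZZ$, on the smooth manifold $V$ which have $c_1=0$, all lie in one K\"ahler class of $V$, and are pairwise deformation inequivalent. For all but finitely many $n$, $(V,\omega_n)$ is not deformation equivalent to any K\"ahler manifold.
\end{thm}

Here $(X,\omega)$ and $(X',\omega')$ are {\em deformation equivalent} if some diffeomorphism pulls $\omega'$ back to a form which is joined to $\omega$ by a path of symplectic forms. The almost complex structures of the $\omega_n$ are all homotopic \cite[Theorem 9]{Wall}, so the classical invariants do not separate these forms. We separate them by counting spheres: there is a fixed class $A\in H_2(V)$ whose genus zero Gromov--Witten invariant with respect to $\omega_n$ equals $n$.

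\medskip

In dimension four it is a long-standing question whether every symplectic form on the K3 surface is equivalent to a K\"ahler form; see \cite{Sal}. In dimension six, Ruan \cite{R1} found inequivalent symplectic forms on one manifold, and Ruan and Tian \cite{RT} found infinitely many, but these examples have $c_1\ne0$. With $c_1=0$, Gross \cite{Gross} and Ruan \cite{R2} exhibited two diffeomorphic projective threefolds which are not deformation equivalent; one of them is $V$. By a boundedness theorem of Wilson \cite{Wil}, algebraic geometry can supply only finitely many deformation classes on this manifold.

The search for symplectic Calabi--Yau 6-manifolds which are not K\"ahler was begun by Smith, Thomas and Yau \cite{STY}. Many examples have since been constructed \cite{FP1,FP2,BK,Akh}, but they are distinguished from each other, and from K\"ahler manifolds, by their topology. To our knowledge two questions have remained open. Can a closed manifold carry infinitely many deformation classes of symplectic forms with $c_1=0$? Can a projective Calabi--Yau threefold carry such a form which is not deformation equivalent to a K\"ahler one? Theorem \ref{main} answers both.

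\medskip

The idea we take from \cite{BK} is that one can twist any number of times along a coisotropic 4-torus without disturbing a trivialization of the canonical bundle. There the twisting is detected by the first homology. We place the torus in the neck of a symplectic sum along a K3 surface, in such a way that the twisting changes no topological invariant. What it does change is the intersection number of two curves in the K3 surface, and this number counts holomorphic spheres crossing the neck.

Several other ingredients have antecedents. The two summands are symplectic versions of the building blocks of \cite{CHNP}. Twisted gluings of Calabi--Yau pieces were used, in order to change the topology, by Akhmedov \cite{Akh} and by Hashimoto and Sano \cite{HS}. Our summands are built by moving the symplectic class of a divisor along a broken line which violates the Hodge index theorem. This device comes from the examples of circle actions due to McDuff \cite{McD2} and Tolman \cite{Tol}.

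\section{Coisotropic Luttinger surgery near a K3 surface}

We describe the symplectic forms on the K3 surface that we need, then the surgery, and then an operation for building the manifolds on which it is performed.

Let $S$ be the smooth K3 surface and $\Lambda=H^2(S;\ZZ)$, which we identify with $H_2(S;\ZZ)$. Let $\mathcal G$ be the set of positive definite 3-planes in $\Lambda\otimes\RR$ which are orthogonal to no class of square $-2$ in $\Lambda$. We use the Torelli theorem in the following form (see \cite{FL} and \cite[Chapter VIII]{BHPV}). Assign to a hyperk\"ahler metric of unit volume on $S$ the 3-plane spanned by the classes of its parallel 2-forms. This gives a bijection from such metrics, modulo diffeomorphisms acting trivially on $\Lambda$, onto $\mathcal G$, and smooth paths in $\mathcal G$ lift to smooth paths of metrics.

Call a symplectic form on $S$ {\em standard} if it is a parallel form of some hyperk\"ahler metric.

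\begin{lem}\label{standard}
\begin{enumerate}
\item[(a)] Cohomologous standard forms are related by a diffeomorphism acting trivially on $\Lambda$.
\item[(b)] K\"ahler forms are standard, and so is every closed form sufficiently $C^0$-close to a standard form.
\item[(c)] Suppose that $a,b\in\Lambda$ have positive square, and that they span either a positive definite plane, or an indefinite plane with $a\cdot b>0$. Then there is a smooth path of standard forms in the classes $(1-t)a+tb$, $0\le t\le1$.
\item[(d)] Let $\omega$ be standard with class $a\in\Lambda$, and let $C\in\Lambda$ satisfy $C^2>0$ and $a\cdot C>0$. Then $C$ is represented by a connected embedded $\omega$-symplectic surface. Its Euler characteristic is $-C^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $a$ be the common class. The planes in $\mathcal G$ containing $a$ are obtained from the connected space of positive 2-planes in $a^\perp$ by removing a locally finite union of submanifolds of codimension two. So they form a connected set. Lift a path in this set to a path of metrics, and apply Moser's theorem to the parallel forms in the class $a$.

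(b) Let $I$ be a complex structure on $S$ with holomorphic 2-form $\psi$. Consider a class whose $(1,1)$-part is a K\"ahler class. It is represented by $\kappa+\operatorname{Re}(c\psi)$, where $\kappa$ is a Ricci-flat K\"ahler form and $c$ is a constant. This form is standard and tames $I$. Since the forms taming $I$ make up a convex set, Moser's theorem gives the following.
\begin{equation}\label{tame}
\parbox{0.85\textwidth}{A closed form which tames $I$, and whose class has K\"ahler $(1,1)$-part, is standard.}
\end{equation}
Both assertions follow, because a standard form is K\"ahler for some $I$ and the hypotheses of (\ref{tame}) are open.

(c) There is a positive 2-plane $P$ such that the projections of $a$ and $b$ to the Lorentzian space $P^\perp$ lie in the same component of the positive cone. In the indefinite case take $P$ orthogonal to $a$ and $b$. In the definite case take $P$ to be the orthogonal complement of $a/|a|+b/|b|$ in a positive 3-plane containing $a$ and $b$. The condition is open, so we may assume that $P^\perp\cap\Lambda=0$.

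Let $a'$ be the projection of $a$ to $P^\perp$. Then $P\oplus\RR a'\in\mathcal G$, so there is a complex structure $I$ with period plane $P$ and K\"ahler class $a'$. It has no curves, and therefore its K\"ahler cone is a whole component of the positive cone. As in (b), $a$ and $b$ are represented by forms taming $I$. The segment joining these forms consists of standard forms by (\ref{tame}).

(d) By (a) we may replace $\omega$ with any standard form in the class $a$. Choose a positive 3-plane $\Pi$ containing $a$ with $\Pi^\perp\cap\Lambda=0$, and a corresponding metric. Let $\kappa$ be the projection of $C$ to $\Pi$. Then $\kappa\cdot a=C\cdot a>0$. Let $I$ be the parallel complex structure whose K\"ahler class is a positive multiple of $\kappa$. The parallel form in the class $a$ tames $I$, and $C$ has type $(1,1)$.

If $v\in\Lambda$ has type $(1,1)$, its projection to $\Pi$ is $\lambda\kappa$ with $\lambda=(v\cdot a)/(C\cdot a)\in\QQ$. Then $v-\lambda C$ is a rational vector orthogonal to $\Pi$, and hence is zero. So the Picard group has rank one and $C$ is ample. On such a K3 surface $|C|$ has no base points \cite[Chapter 2]{Huy}, and its general member is a smooth connected curve. The last statement is the adjunction formula.
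\end{proof}

\begin{lem}\label{torus}
There are a standard form $\omega_S$ on $S$, a symplectic embedding $\Sigma\times Q\subset S$ of the product of a 2-torus and an annulus, and an orthogonal splitting
$$\Lambda=\langle e,f\rangle\oplus\langle r_1,s_1\rangle\oplus\langle r_2,s_2\rangle\oplus\Lambda_1\oplus\Lambda_2$$
with the following properties. Each of the three pairs consists of vectors of square zero with product one, and $\Lambda_i\cong-E_8$. The class of $\omega_S$ is $h=e+2f$. Finally $r_i=[\gamma_i\times S^1]$, where $\gamma_1,\gamma_2$ is a basis of $H_1(\Sigma)$ and $S^1$ is the core of $Q$.
\end{lem}

\begin{proof}
Let $R$ be the rational elliptic surface $y^2=x^3+a(t)$, where $a$ has degree six, simple roots, and $a(0)\ne0$. Write $\sigma_R$ for the zero section and $\Phi$ for the fiber class. All fibers are irreducible, so $\sigma_R+\frac54\Phi$ is ample by Nakai's criterion. Let $\omega'$ be a K\"ahler form in this class.

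Over a small disk $\Delta$ around $t=0$ the surface is a holomorphic product $\Sigma\times\Delta$, with $\sigma_R=\{0\}\times\Delta$. There the $\QQ$-line bundle $\sigma_R+\frac54\Phi$ is pulled back from $\Sigma$. Hence $\omega'=\omega_\Sigma+dd^cu$, where $\omega_\Sigma$ is flat and $u$ is smooth. Adding one quarter of the current of integration over the central fiber changes the class to $\sigma_R+\frac32\Phi$ and the potential to $u+\frac14\log|t|^2$. Replace this potential by its regularized maximum with $|t|^2-c$, where $c$ is so large that nothing changes near $\partial\Delta$. The result is a K\"ahler form in the class $\sigma_R+\frac32\Phi$ which is a product over a smaller disk $\Delta'$.

Pull back $R$ by the double cover of the base branched at two points of $\Delta'$. This gives a K3 surface, the fiber sum of two copies of $R$, which we identify with $S$. The preimage of $\Delta'$ is an annulus $Q$. The pulled-back form is K\"ahler except along the two ramification fibers in $\Sigma\times Q$. Replace its $Q$-component by an area form which has the same total area and agrees with it near $\partial Q$. This gives a K\"ahler form $\omega_S$ in the class $\sigma+3f$, where $f$ is the fiber and $\sigma$ is the section, of square $-2$. Put $e=\sigma+f$. The splitting is the usual one for this fiber sum, in which $r_1$ and $r_2$ are the rim tori \cite[\S3.1]{GS}.
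\end{proof}

Choose coordinates $(y,w)\in(-\epsilon,\epsilon)\times\RR/2\pi\ZZ$ near the core of $Q$ in which the area form is $dw\,dy$. Let $g(y)$ be a smooth function equal to $0$ for $y\le-\epsilon/3$ and to $1$ for $y\ge\epsilon/3$. Then
$$\phi(y,w,\xi)=(y,\,w+2\pi g(y),\,\xi),\qquad \xi\in\Sigma,$$
extends by the identity to a symplectomorphism of $(S,\omega_S)$.

Now suppose that a symplectic 6-manifold $X$ contains $(S,\omega_S)\times Q'$, where $Q'$ is an annulus with coordinates $(x,z)\in(-\epsilon,\epsilon)\times\RR/2\pi\ZZ$ and area form $dx\,dz$. Cut $X$ along the hypersurface $\{x=0\}=S\times S^1$ and reglue by $\phi^k\times\mathrm{id}$. The result is again symplectic.

This operation changes nothing outside the region $D^2\times T^2\times\Sigma$ with coordinates $(x,y)$, $(z,w)$ and $\xi$, on which the form is $dx\,dz+dw\,dy+\omega_\Sigma$. Using $w\pm2\pi kg(y)$ in place of $w$ on the side $x>0$, one sees that the reglued region is again $D^2\times T^2\times\Sigma$, attached by a map under which $w$ winds $\pm k$ times around $\partial D^2$. Thus, up to the sign of $k$, the operation is $\frac1k$ coisotropic Luttinger surgery along the 4-torus $T^2\times\Sigma$ in the sense of \cite{BK}. For Luttinger's original surgery \cite{Lut}, the description by cutting along a hypersurface appears in \cite{ADK}.

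\begin{lem}\label{twist}
After possibly replacing $\phi$ by its inverse, $\phi^k$ acts on $\Lambda$ by
$$\tau^k(v)=v+k\big((v\cdot r_1)\,r_2-(v\cdot r_2)\,r_1\big).$$
\end{lem}

\begin{proof}
Represent $v$ by a surface which meets the support of $\phi$ in the product of an interval and a 1-cycle $c\subset\Sigma\times S^1$. Write $[c]=n_1\gamma_1+n_2\gamma_2+n_3[S^1]$. The class $\phi_*v-v$ is swept out by rotating $c$ once in the $w$ direction, so it equals $\pm(n_1r_1+n_2r_2)$. Computing intersections in $\Sigma\times S^1$ gives $(v\cdot r_2,\,v\cdot r_1)=\pm(n_1,-n_2)$. Both signs are independent of $v$. The formula for $k=\pm1$ follows, and it can be iterated because $r_i\cdot r_j=0$.
\end{proof}

The manifolds to which we apply the surgery are built by the following operation. By a {\em pair} we mean a closed symplectic 6-manifold $(Y,\Omega)$ with an embedding $S\subset Y$ such that $\Omega|_S$ is standard. We write $D\in H^2(Y;\ZZ)$ for the Poincar\'e dual of $S$.

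\begin{lem}\label{blow}
Let $(Y,\Omega)$ be a pair with $L=[\Omega]$ integral. Put $a=L|_S$ and $\nu=D|_S$, and let $C\in\Lambda$ satisfy $C^2>0$ and $a\cdot C>0$. Let $\beta:\tilde Y\to Y$ be the blow-up along a connected symplectic surface in $S$ representing $C$, with exceptional divisor $E$. Identify $S$ with its proper transform, which is dual to $\tilde D=\beta^*D-E$.
\begin{enumerate}
\item[(a)] For small $\delta>0$, $\tilde Y$ is a pair with symplectic class $\beta^*L+\delta\tilde D$. The form tames an almost complex structure $\tilde J$ for which $\beta$ is pseudoholomorphic with respect to an $\Omega$-tame $J$. The structure $\tilde J$ is integrable near $E$, and near $S$ it is induced by a connection on the normal bundle.
\item[(b)] Put $b=a+\nu-C$, and suppose that $a,b$ satisfy the hypothesis of Lemma \ref{standard}(c). Then the form in (a) can be deformed so that $\tilde Y$ is a pair with symplectic class $\tilde L=\beta^*L+\tilde D$. Moreover $\tilde L|_S=b$.
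\item[(c)] One has $c_1(\tilde Y)=\beta^*c_1(Y)-E$ and $\chi(\tilde Y)=\chi(Y)-C^2$. With $b$ and $\tilde L$ as in (b),
\begin{align*}
\tilde L^3&=L^3+a^2+a\cdot b+b^2,\\
p_1(\tilde Y)\cdot\beta^*L&=p_1(Y)\cdot L-3\,a\cdot C,\\
p_1(\tilde Y)\cdot\tilde D&=-48+(b-a)^2.
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
(a) The surface exists by Lemma \ref{standard}(d), and we also denote it by $C$. Choose a tame almost complex structure on $S$ which, on a tubular neighborhood $U$ of $C$, is that of a holomorphic line bundle over a Riemann surface. Choose a Hermitian connection on the symplectic normal bundle of $S$ which over $U$ is pulled back from $C$. These data define an almost complex structure near $S$ in $Y$. It tames $\Omega$ along $S$, and near $C$ it is the complex structure of a rank two holomorphic bundle over $C$. Extend it to a tame $J$ on $Y$, and let $(\tilde Y,\tilde J)$ be the complex blow-up along $C$. Near the proper transform, $\tilde J$ has the same form as $J$, with the normal bundle twisted by $-C$.

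The line bundle with Chern class $-E$ has degree one on the fibers of $E\to C$. So there is a closed form $\theta$ in the class $\tilde D$ which is positive on these fibers. Now $\beta^*\Omega(v,\tilde Jv)\ge0$, with equality only if $v$ is zero or tangent to such a fiber. By compactness $\beta^*\Omega+\delta\theta$ tames $\tilde J$ for small $\delta>0$, as in \cite{McD1}. Its restriction to $S$ is $\Omega|_S+\delta\theta|_S$, which is standard by Lemma \ref{standard}(b).

(b) Put $\tilde\nu=\tilde D|_S=b-a$. By Lemma \ref{standard}(a) and (c) there is a path $\omega_t$, $\delta\le t\le1$, of standard forms in the classes $a+t\tilde\nu$ which begins with the form just constructed on $S$. Let $\pi:M\to S$ be the normal circle bundle, with fibers of length one. Choose connection forms $\alpha_t$ with $d\alpha_t=\pi^*\partial_t\omega_t$. Then
$$\pi^*\omega_t+dt\wedge\alpha_t$$
is closed and nondegenerate on $M\times[\delta,1]$.

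By the symplectic neighborhood theorem, a punctured neighborhood of $S$ is modeled on $\pi^*\omega_\delta+d((t-\delta)\alpha_\delta)$ for $t$ slightly less than $\delta$, where $\delta-t$ is the area of a normal disk. So $\tilde Y\setminus S$ is the interior of a compact symplectic manifold with boundary $M\times\{\delta\}$. Attach $M\times[\delta,1]$ to it and perform a symplectic cut \cite{Ler} at $t=1$. This gives a new symplectic form on $\tilde Y$ which restricts to $\omega_1$ on $S$. It agrees with the old form away from $S$, and the normal disks have gained area $1-\delta$. Hence its class is $\beta^*L+\tilde D$. Cutting at intermediate values of $t$ gives the deformation.

(c) The blow-up replaces $C$ by a 2-sphere bundle over $C$, which gives the Euler characteristic. Factoring $\tilde L^3-(\beta^*L)^3$ gives the formula for $\tilde L^3$. The usual formulas for the Chern classes of a blow-up hold in the symplectic category \cite{GP}. They give the stated value of $c_1$, and also $p_1(\tilde Y)=\beta^*p_1(Y)+E^2-2\beta^*[C]$. Since $E^2\cdot\beta^*L=-a\cdot C$, this computes $p_1\cdot\beta^*L$. Finally, $p_1(\tilde Y)\cdot\tilde D=p_1(S)+\tilde\nu^2$ and $p_1(S)=-48$.
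\end{proof}

\section{Producing symplectic forms with $c_1=0$ on a Calabi--Yau threefold}

We treat three threefolds at once. For $j=0,1,2$, let $V_j\subset\CP^1\times\CP^4$ be a general complete intersection of hypersurfaces of bidegrees $(j,1)$ and $(2-j,4)$. Thus $V_0$ is the threefold $V$ of Theorem \ref{main}, $V_1$ is cut out by two ample divisors, and $V_2$ is an ample divisor in the product of $\CP^1$ and a quartic threefold.

By the Lefschetz theorem $V_j$ is simply connected with torsion-free homology, and $H^2(V_j;\ZZ)$ has as a basis the hyperplane classes $F$ of $\CP^1$ and $H$ of $\CP^4$. The adjunction formula gives $c_1=0$,
$$c_2=6H^2+(8-3j)FH,\qquad c_3=-20H^3-(32-15j)FH^2.$$
Therefore
\begin{equation}\label{Vinv}
\begin{gathered}
F^2=0,\qquad H^2F=4,\qquad H^3=2+3j,\\
p_1\cdot F=-48,\qquad p_1\cdot H=-88-12j,\qquad \chi=-168.
\end{gathered}
\end{equation}
Let $A\in H_2(V_j;\ZZ)$ be the class with $F\cdot A=1$ and $H\cdot A=-5$.

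\bigskip

We now choose some vectors in $\Lambda$, in the notation of Lemma \ref{torus}. Put $m_1=2$ and $m_2=2+j$. For $i=1,2$ choose a primitive vector $u_i\in\Lambda_i$ with $u_i^2=16-10m_i$. In the usual coordinates on $E_8$ one can take
$$(1,1,1,1,0,0,0,0),\quad(3,2,1,0,0,0,0,0),\quad(4,2,1,1,1,1,0,0)$$
for $m_i=2,3,4$ respectively. These are primitive because each has product one with the root $(0,0,1,0,0,0,0,1)$. Define
\begin{equation}\label{vectors}
\begin{split}
a_i&=-e+(6-5m_i)f+(8-m_i)r_i+u_i,\\
b_i&=(4-2m_i)f+(m_i+2)r_i+s_i.
\end{split}
\end{equation}

Fix $i$ and drop it from the notation. The Gram matrix of $a,b,h$ is
\begin{equation}\label{gram}
\begin{pmatrix}4&4+m&4-5m\\ 4+m&4+2m&4-2m\\ 4-5m&4-2m&4\end{pmatrix}.
\end{equation}
The plane spanned by $a,b$ has determinant $-m^2$, and $a\cdot b>0$. The plane spanned by $b,h$ has determinant $4m(6-m)>0$. So Lemma \ref{standard}(c) applies to both. Put
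$$C_0=5a-b,\qquad C_1=2b-a-h,\qquad C_2=h-b.$$
Then $C_0+C_1+C_2=4a$, and (\ref{gram}) gives
\begin{equation}\label{walls}
\begin{aligned}
C_0^2&=64-8m,&\qquad C_1^2&=2m,&\qquad C_2^2&=6m,\\
a\cdot C_0&=16-m,& b\cdot C_1&=5m,& h\cdot C_2&=2m.
\end{aligned}
\end{equation}
All six numbers are positive.

The vector $a$ is primitive of square $4$. Diffeomorphisms of $S$ act transitively on such vectors, since they realize every isometry of $\Lambda$ which preserves the orientation of positive 3-planes \cite{Bor}. So we can identify $S$ with a smooth quartic in $\CP^3$ in such a way that the hyperplane class $L_0$ restricts to $a$. With the Fubini--Study form this is a pair, with normal class $4a$. We modify it three times, suppressing pullbacks from the notation.
\begin{enumerate}
\item Apply Lemma \ref{blow}(b) to $C_0$. The normal class becomes $b-a$. The symplectic class becomes $L_1=5L_0-E_0$, which restricts to $b$.
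\item Apply Lemma \ref{blow}(b) to $C_1$. The normal class becomes $h-b$. The symplectic class becomes $L_2=9L_0-2E_0-E_1$, which restricts to $h$.
\item Apply Lemma \ref{blow}(a) to $C_2$, with $\delta<\frac12$. The normal class becomes zero. The symplectic class becomes $L_2+\delta D$, where $D=4L_0-E_0-E_1-E_2$.
\end{enumerate}

Call the resulting pair $Z$, or $Z_i$ when the index matters. It is simply connected with torsion-free homology, and $c_1(Z)=D$. The classes $L_0,L_1,L_2,D$ form a basis of $H^2(Z;\ZZ)$ and restrict to $a,b,h,0$. Let $B\in H_2(Z)$ be the class of a fiber of the last exceptional divisor, so that $D\cdot B=1$ and $L_2\cdot B=0$. Lemma \ref{blow}(c), together with (\ref{gram}) and (\ref{walls}), gives
\begin{equation}\label{Zinv}
\begin{split}
L_2^3&=1+(12+3m)+12=25+3m,\\
p_1\cdot L_2&=4-3(16-m)-48-15m+(6m-48)-6m=-140-12m,\\
\chi(Z)&=4-(64-8m)-2m-6m=-60.
\end{split}
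\end{equation}

By Lemma \ref{standard}(a) we may assume that the symplectic form of $Z_i$ restricts to $\omega_S$ on $S$. Since the normal bundles are trivial, we can form the symplectic sum \cite{Gompf} of $Z_1$ and $Z_2$ along $S$. Let $X_k$ be the sum in which $S\subset Z_2$ is identified with $S\subset Z_1$ by $\phi^k$. It contains a neck $S\times Q'$, and it is obtained from $X_0$ by the surgery of the previous section.

The next theorem is our main result. Together with Lemma \ref{rigid} it implies Theorem \ref{main}.

\begin{thm}\label{result}
Let $j\in\{0,1,2\}$ and $k\in\ZZ$. The symplectic manifold $X_k$ satisfies $c_1(X_k)=0$. For a suitable area of the neck, independent of $k$, there is an orientation-preserving diffeomorphism $X_k\to V_j$ which carries the symplectic class to $H+6F$. Under this diffeomorphism the genus zero Gromov--Witten invariant of the class $A$ is
$$\GW_A(X_k)=4+2j-k.$$
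\end{thm}

The theorem is the combination of Propositions \ref{chern}, \ref{diffeo} and \ref{count} below. We start with the canonical class.

\begin{prop}\label{chern}
$c_1(X_k)=0$.
\end{prop}

\begin{proof}
Write $S\times D^2$ for a neighborhood of $S$ in $Z_i$, with complex coordinate $\zeta_i$ on the disk. Use a compatible almost complex structure which is a product there. Because $c_1(Z_i)=D$, the canonical bundle has a smooth section with a simple pole along $S$ and no zeros. Because $H^1(S;\ZZ)=0$, we may assume that near $S$ this section is $\psi\wedge d\zeta_i/\zeta_i$, for any given nowhere zero section $\psi$ of the canonical bundle of $S$.

The gluing identifies the two punctured disks by a map isotopic to an inversion. Hence it matches the homotopy classes of $d\zeta_1/\zeta_1$ and $d\zeta_2/\zeta_2$. It also matches the homotopy classes of the sections over $S$, again because $H^1(S;\ZZ)=0$. So the two sections patch together to a trivialization of the canonical bundle of $X_k$.
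\end{proof}

The following lemma is the reason that the topology does not depend on $k$. Let $N_i\subset\Lambda$ be the span of $a_i,b_i,h$.

\begin{lem}\label{lattice}
For every $k$, $N_1\cap\tau^kN_2=\ZZ h$, and $\Lambda/(N_1+\tau^kN_2)$ is torsion-free.
\end{lem}

\begin{proof}
Since $\tau h=h$, it suffices to show that $h,a_1,b_1,\tau^ka_2,\tau^kb_2$ are part of a basis of $\Lambda$. It is enough to check this in $\Lambda/\langle r_1,r_2\rangle$, on which $\tau$ acts trivially. There $h$ is a primitive vector of the summand $\langle e,f\rangle$. Modulo this summand, the other four vectors are $u_1,s_1,u_2,s_2$ by (\ref{vectors}). These are primitive vectors in four different direct summands.
\end{proof}

\begin{prop}\label{diffeo}
There is an orientation-preserving diffeomorphism $X_k\to V_j$. For a suitable area of the neck, independent of $k$, it carries the symplectic class to $H+6F$.
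\end{prop}

\begin{proof}
Let $Z_i^\circ$ be the complement of $S\times D^2$ in $Z_i$. An exceptional sphere meets $S$ transversely in one point, so $Z_i^\circ$ is simply connected. Hence $X_k$ is simply connected.

Since $H^1(S)=0$, the exact sequences of $(Z_i,Z_i^\circ)$ show that
$$H^2(Z_i^\circ)=H^2(Z_i)/\ZZ D\cong N_i$$
and that $H_2(Z_i^\circ)$ injects into $H_2(Z_i)$. In particular $H_2(Z_i^\circ)$ is torsion-free, and therefore so is $H^3(Z_i^\circ)$. The Mayer--Vietoris sequence for $X_k=Z_1^\circ\cup_{S\times S^1}Z_2^\circ$ reads
$$0\to\ZZ\to H^2(X_k)\to N_1\oplus\tau^kN_2\to\Lambda\to H^3(X_k)\to H^3(Z_1^\circ)\oplus H^3(Z_2^\circ).$$
The first $\ZZ$ is generated by the class dual to a copy of $S$ in the neck, which we again call $D$. By Lemma \ref{lattice}, $H^2(X_k)\cong\ZZ^2$ and $H^3(X_k)$ is torsion-free. By duality all the homology of $X_k$ is torsion-free.

Attach $S\times D^2\times[0,1]$ to $(Z_1\sqcup Z_2)\times[0,1]$, using $\phi^k$ at one end. This gives a cobordism from $Z_1\sqcup Z_2$ to $X_k$ which is homotopy equivalent to $Z_1\cup_SZ_2$. The classes $L_2\in H^2(Z_1)$ and $L_2\in H^2(Z_2)$ both restrict to $h=\tau^kh$. So they extend to a class on the cobordism, which restricts to a class $L$ on $X_k$. By the exact sequence, $L$ and $D$ form a basis of $H^2(X_k)$.

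Restricting to $S$ gives $D^2=0$, $L^2D=h^2=4$ and $p_1\cdot D=-48$. Cobordism invariance, (\ref{Zinv}) and $m_1+m_2=4+j$ give
$$L^3=62+3j,\qquad p_1\cdot L=-328-12j.$$
Also $\chi(X_k)=-60-60-2\cdot24=-168$. By (\ref{Vinv}) these are exactly the invariants of $V_j$, under the isomorphism
$$L\mapsto H+5F,\qquad D\mapsto F.$$
Both manifolds are spin, and they have the same $b_3$ because they have the same $b_2$ and $\chi$. By Wall's theorem \cite[Theorem 5]{Wall}, closed simply connected spin 6-manifolds with torsion-free homology are classified up to orientation-preserving diffeomorphism by $b_3$, the cubic form on $H^2$, and $p_1$. So the diffeomorphism exists. It induces the displayed isomorphism, by Lemma \ref{rigid} below.

Glue cycles representing $B\in H_2(Z_1)$ and $B\in H_2(Z_2)$ which meet $S$ at the same point, outside the support of $\phi$. The resulting class has product $0$ with $L$ and $1$ with $D$, so it corresponds to $A$. The symplectic class restricts to $L_2$ on each $Z_i^\circ$, so it equals $L+tD$, where $t$ is the area of this cycle. The number $t$ is independent of $k$, and $t\le2\delta<1$. Lengthening the neck deforms the symplectic form and increases $t$, so we can arrange that $t=1$.
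\end{proof}

It remains to count spheres. Write $C^{(i)}=h-b_i$ for the class of the last curve blown up in the construction of $Z_i$.

\begin{prop}\label{count}
$\GW_A(X_k)=C^{(1)}\cdot\tau^kC^{(2)}=4+2j-k$.
\end{prop}

\begin{proof}
We use the simplest case of the symplectic sum formula \cite{LR,IP}, in which the curves cross the neck once. Let $B_i\in H_2(Z_i)$ satisfy $D\cdot B_i=1$. Consider the moduli space of genus zero stable maps of class $B_i$ relative to $S$, marked only at the point of contact. Since $c_1(Z_i)\cdot B_i=1$, its virtual real dimension is two. Evaluation at the marked point therefore defines a relative invariant $\Psi_i(B_i)\in H_2(S;\QQ)$. There are no rim tori in $X_k$, because $H_1(S)=0$. The class $A$ is determined by $D\cdot A=1$ and $L\cdot A=0$, so the formula states that
\begin{equation}\label{sum}
\GW_A(X_k)=\sum\Psi_1(B_1)\cdot\tau^k\Psi_2(B_2),
\end{equation}
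where the sum is over all $B_1,B_2$ with $D\cdot B_i=1$ and $L_2\cdot B_1+L_2\cdot B_2=0$.

We compute $\Psi_i$ with the almost complex structure $\tilde J$ which Lemma \ref{blow}(a) provides for the last blow-up $\beta:Z_i\to Y$. Its form near $S$ makes it admissible for the relative theory. The class $L_2$ is represented by $\beta^*\Omega$, where $\Omega$ tames $J$ on $Y$. Hence $L_2$ is nonnegative on every $\tilde J$-holomorphic curve, and it vanishes only on curves contracted by $\beta$. A relative stable map projects to a stable map to $Z_i$ in the same class. So only the terms with $L_2\cdot B_1=L_2\cdot B_2=0$ can contribute to (\ref{sum}).

For such a term, every nonconstant component of the projected map covers a fiber of the last exceptional divisor. In particular none lies in $S$. Each of these fibers meets $S$ transversely in one point, and $D\cdot B_i=1$. So $B_i=B$, and the relative stable map is the inclusion of a single fiber. The moduli space is therefore the curve which was blown up, and the evaluation map is its inclusion in $S$.

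Near the exceptional divisor $\tilde J$ is integrable, and each fiber has normal bundle $\mathcal O\oplus\mathcal O(-1)$. Thus the moduli space is regular and carries its complex orientation. It follows that $\Psi_i(B)=C^{(i)}$, which proves the first equality.

From (\ref{vectors}) we have $b_1\cdot b_2=0$, $C^{(2)}\cdot r_1=0$ and $C^{(1)}\cdot r_1=C^{(2)}\cdot r_2=-1$. Lemma \ref{twist} gives $\tau^kC^{(2)}=C^{(2)}+kr_1$. Hence
\[
C^{(1)}\cdot\tau^kC^{(2)}=4-(4-2m_1)-(4-2m_2)-k=4+2j-k.\qedhere
\]
\end{proof}

To see that these forms are inequivalent, and not merely different, we must rule out diffeomorphisms which move the class $A$.

\begin{lem}\label{rigid}
An automorphism of $H^2(V_j;\ZZ)$ which preserves the cubic form and the linear form $p_1$ is the identity.
\end{lem}

\begin{proof}
The classes $v$ with $v^2=0$ are the multiples of $F$, and $p_1\cdot F\ne0$. So the automorphism fixes $F$ and sends $H$ to $\pm H+cF$ for some integer $c$. By (\ref{Vinv}), the function $4v^3+p_1\cdot v$ takes the value $\mp80$ on $\pm H+cF$. Thus the sign is positive, and then $p_1\cdot F\ne0$ forces $c=0$.
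\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We prove it for each $V_j$. Let $\omega_n$ be the form on $V_j$ obtained from $X_k$ with $k=4+2j-n$. By Theorem \ref{result} it has $c_1=0$, it lies in the K\"ahler class $H+6F$, and $\GW_A(\omega_n)=n$. A deformation equivalence between $\omega_n$ and $\omega_{n'}$ preserves the orientation and $p_1$. So it fixes $A$ by Lemma \ref{rigid}. Since Gromov--Witten invariants are deformation invariant, $n=n'$.

Suppose that $(V_j,\omega_n)$ is deformation equivalent to a K\"ahler manifold $W$. Then $W$ is a simply connected K\"ahler threefold with $c_1=0$. So it is projective with $h^{2,0}=0$, and its Picard number is two. Wilson \cite{Wil} proved that the smooth simply connected Calabi--Yau threefolds of Picard number two with a given cubic form and a given linear form $c_2$ lie in finitely many families. The members of a connected family, with any K\"ahler forms, are deformation equivalent as symplectic manifolds. By the previous paragraph, each family accounts for at most one value of $n$.
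\end{proof}

\section{Concluding remarks}

The same phenomenon occurs in every higher even dimension. Give $V\times T^{2d}$ the product of $\omega_n$ and a linear form. By the product formula, the three-point genus zero invariants of the class $A$ on integral cohomology classes generate the subgroup $n\ZZ$, while those of $-A$ vanish. A diffeomorphism of $V\times T^{2d}$ acts on the cohomology ring of the universal cover and preserves its $p_1$. So by Lemma \ref{rigid} it sends $A$ to $\pm A$. The forms with $n\ge1$ are therefore pairwise deformation inequivalent.

One can see where the construction leaves K\"ahler geometry. The plane spanned by $b_i$ and $h$ is positive definite, which the Hodge index theorem forbids for two classes of type $(1,1)$. The resulting freedom in (\ref{gram}) is what lets us match the invariants of a given projective threefold. We expect that other choices will handle many more threefolds fibered by K3 surfaces.

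Some questions remain. The K\"ahler form of $V$ has $\GW_A=0$, since $H$ is nef and $H\cdot A<0$, so no $\omega_n$ with $n\ne0$ is deformation equivalent to it. We do not know whether $\omega_0$ is. Our method also requires a K3 surface with trivial normal bundle, and so it says nothing about threefolds with $b_2=1$, such as the quintic, or about the 6-torus.

\end{document}
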